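\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sys}{sys}

\begin{document}

\title{Uniqueness of Einstein Metrics with Prescribed Conformal Infinity of Negative Yamabe Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global uniqueness theorems for Einstein fillings, of arbitrary topology, of conformal manifolds whose Yamabe constant may be arbitrarily negative. If the limit set of a convex cocompact group in $S^n$ has dimension at most $n(n-2)/(n+2)$, then the boundary of any sufficiently large finite cover of the associated hyperbolic manifold has no other Einstein filling. The Yamabe constant changes sign at the smaller dimension $(n-2)/2$. We also show that connectedness of the boundary, absence of cusps and volume non-collapse follow from a spectral condition on a covering of the conformal infinity which is weaker than positive scalar curvature. Finally, we prove a pointwise positivity theorem, with rigidity, for the stress-energy tensor.
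\end{abstract}

\maketitle

\section{Introduction.}

Let $(M,[\gamma])$ be a closed connected conformal manifold of dimension $n\geq 3$. By an \emph{Einstein filling} of $(M,[\gamma])$ we mean a complete connected $(n+1)$-manifold $(X,g)$ with
\begin{equation}\label{e1.1}
Ric_g=-ng,
\end{equation}
one of whose ends is conformally compact with conformal infinity $(M,[\gamma])$. Nothing is assumed about the topology of $X$ or about its other ends. If there are no other ends, then $X$ is conformally compact with boundary $M$.

In \cite{A2}, Anderson studied existence and uniqueness through the boundary map $\Pi$, which sends a conformally compact Einstein metric to its conformal infinity. He identified the formation of cusps as the obstacle to a global theory, and excluded cusps when $\gamma$ has positive scalar curvature. The global theory has since advanced a great deal under this sign condition. Loren \cite{Lo} and Mazurowski--Wang--Yao--Zhou \cite{MWYZ}, building on Chang--Ge \cite{CG}, obtain fillings on $B^4$ for positive classes on $S^3$. Uniqueness among fillings of all topological types is known for the round sphere \cite{Q,DJ,LQS}, for nearby classes \cite{CGJQ}, and for $S^1\times S^{n-1}$ with a long circle and its perturbations \cite{CYZ}. In all these uniqueness results the Yamabe constant $Y(M,[\gamma])$ is close to $Y(S^n)$, and a basic tool is the inequality of Dutta--Javaheri and Li--Qing--Shi,
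\begin{equation}\label{e1.2}
\frac{\vol B_p(r)}{\vol_{\HH^{n+1}}B(r)}\ \geq\ \Big(\frac{Y(M,[\gamma])}{Y(S^n)}\Big)^{n/2}.
\end{equation}

When the Yamabe constant is negative, \eqref{e1.2} is no longer available. Neither is the theorem of Witten--Yau \cite{WY} that the boundary is connected. We know of no earlier uniqueness theorem in this range which allows fillings of arbitrary topology. The main result of this paper is such a theorem.

Let $\Gamma_0$ be a torsion-free convex cocompact group of isometries of $\HH^{n+1}$. Let $\Lambda\subset S^n$ be its limit set, $\delta$ the Hausdorff dimension of $\Lambda$, and $\Omega=S^n\setminus\Lambda$. Fix a $\Gamma_0$-invariant metric $\gamma$ on $\Omega$ conformal to the round one. Let $\mathcal G$ be the class of torsion-free convex cocompact groups which have limit set $\Lambda$ and preserve $\gamma$. For $\Gamma\in\mathcal G$, set
\[
M_\Gamma=\Omega/\Gamma,\qquad \sys M_\Gamma=\inf\{d_\gamma(x,\phi x):x\in\Omega,\ 1\neq\phi\in\Gamma\}.
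\]
By residual finiteness, $\Gamma_0$ has subgroups of finite index with arbitrarily large systole. They all belong to $\mathcal G$.

\begin{maintheorem}\label{tA}
Suppose that
\begin{equation}\label{e1.3}
\delta\ \leq\ \delta_n:=\frac{n(n-2)}{n+2}.
\end{equation}

{\rm(i)} There is a constant $R=R(\Omega,\gamma)$ such that if $\Gamma\in\mathcal G$ and $\sys M_\Gamma\geq R$, then $\HH^{n+1}/\Gamma$ is the only Einstein filling of $(M_\Gamma,[\gamma])$, up to an isometry inducing the identity on $M_\Gamma$.

{\rm(ii)} Given $\varepsilon>0$, there are $R_\varepsilon,\kappa_\varepsilon>0$ with the following property. Suppose $\sys M_\Gamma\geq R_\varepsilon$ and $\gamma'$ is a smooth metric on $M_\Gamma$ with $\|\gamma'-\gamma\|_{C^2}\leq\kappa_\varepsilon$. Then every Einstein filling of $(M_\Gamma,[\gamma'])$ is conformally compact with boundary $M_\Gamma$, and its sectional curvatures lie within $\varepsilon$ of $-1$.
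\end{maintheorem}

By Schoen--Yau \cite{SY} and Nayatani \cite{N}, the Yamabe constant of $M_\Gamma$ is negative exactly when $\delta>(n-2)/2$. In that case it tends to $-\infty$ with the degree of the cover. Since $\delta_n>(n-2)/2$, Theorem~\ref{tA} gives conformal classes of arbitrarily negative Yamabe constant with exactly one filling, in every dimension. For $4$-manifolds, these come from Schottky groups with $\frac12<\delta\leq\frac35$. In high dimensions $\delta_n>n-4$, so the range of $\delta$ is nearly twice that of positive scalar curvature. The case of a round limit set gives the following.

\begin{corollary}\label{c1.1}
Let $n=k+m$ with $m\geq2$, and suppose $k\geq3$, or $k=2$ and $m\leq4$. If $N$ is a closed hyperbolic $m$-manifold of injectivity radius at least $R(n)$, then the only Einstein filling of $S^k(1)\times N$ is the hyperbolic metric on $B^{k+1}\times N$.
\end{corollary}

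Here the scalar curvature is negative as soon as $m>k$. The corollary is false for $k=1$, where $\delta=n-2$, and the hypothesis on the systole in Theorem~\ref{tA} cannot be dropped; see Remark~\ref{r4.2}.

The mechanism behind Theorem~\ref{tA} is not special to conformally flat classes. For a general metric $\gamma$, with scalar curvature $s_\gamma$, the relevant condition is the positivity of the operator
\begin{equation}\label{e1.4}
\mathcal S=-\frac{4(n-1)(n+2)}{n^2}\,\Delta_\gamma+s_\gamma
\end{equation}
on a covering of $M$. Following \cite{A2}, the \emph{width} of a filling is the supremum of the geodesic defining function of $\gamma$, extended to all of $X$ by distance; see \eqref{e2.5}.

\begin{maintheorem}\label{tB}
Let $(X,g)$ be an Einstein filling of $(M,[\gamma])$, and let $\hat M\to M$ be the covering whose fundamental group is the kernel of $\pi_1(M)\to\pi_1(X)$. Suppose the bottom $\lambda$ of the $L^2$ spectrum of $\mathcal S$ on $\hat M$ is positive. Then $X$ is conformally compact with boundary $M$, the map $\pi_1(M)\to\pi_1(X)$ is onto, and
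\begin{equation}\label{e1.5}
Wid\,X\ \leq\ 2\sqrt{n(n-1)/\lambda}.
\end{equation}
Moreover, \eqref{e1.2} holds for all balls in the universal cover of $X$, with $Y(M,[\gamma])$ replaced by the Yamabe constant $Y(\hat M,[\gamma])$, which is positive.
\end{maintheorem}

The constant $Y(\hat M,[\gamma])$ is defined using test functions of compact support. If $s_\gamma>0$, then $\lambda\geq\min s_\gamma$, and one recovers the Witten--Yau theorem and a width bound of the kind used in \cite[\S5]{A2}. The hypothesis is strictly weaker than this. On $S^k\times\HH^m$, with $\delta=m-1$, one computes
\[
\lambda=\frac{(n-1)(n+2)}{n^2}\,(\delta_n-\delta)(n-\delta),
\]
so the exponent $\delta_n$ appears again.

The last result needs no restriction on the limit set or the systole. For a conformally flat conformal infinity, let $T$ be the undetermined term in the Fefferman--Graham expansion, i.e.\ the stress-energy tensor; see \eqref{e2.2}. It is trace-free, and it vanishes for hyperbolic fillings.

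\begin{maintheorem}\label{tC}
Let $(M,[\gamma])$ be the conformal double of a conformally compact hyperbolic $n$-manifold along its non-empty boundary $F$, and let $\nu$ be normal to $F$. Then every Einstein filling $(X,g)$ of $(M,[\gamma])$ satisfies
\begin{equation}\label{e1.6}
T(\nu,\nu)\geq0\quad\text{at every point of }F.
\end{equation}
If equality holds at one point, then $(X,g)$ is hyperbolic.
\end{maintheorem}

For $k\geq1$, the product $S^k(1)\times N$, with $N$ closed hyperbolic or a circle, is such a double across each great hypersphere of $S^k$. Hence $T$ is positive definite on $TS^k$ for every filling which is not hyperbolic. In particular, for $S^{n-1}\times S^1$ the energy density $-T(\partial_\theta,\partial_\theta)$ of such a filling is positive at every point. This is a pointwise form of the positive energy theorem behind the uniqueness of anti-de Sitter space \cite{BGH,Q}, and the filling need not be static.

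These results do not settle whether $\Pi$ is surjective for $B^4$, the main question left open in \cite{A2}. We also do not know whether Theorem~\ref{tA} holds for $\delta_n<\delta<n-2$.

The proofs use the function on $M$ obtained by renormalizing the distance from an interior point. This function, and the two inequalities it satisfies, go back to \cite{DJ,LQS}. They were combined with the sharp Sobolev inequality in \cite{CG,Lo,MWYZ} to prove rigidity for the conformal infinity $\RR^3$, the complement of a point in $S^3$. The new observation is that volume comparison places this function in $L^{2n/(n-2)}$ on a covering of $M$, and that this bound can replace positivity of the Yamabe constant. We set up the function in \S2 and treat coverings in \S3. In \S4 we show that a large systole forces $\pi_1(M)$ to inject into $\pi_1(X)$, and prove Theorem~\ref{tA}. Theorem~\ref{tC} is proved in \S5.

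\section{Background Results}

Let $(X,g)$ be an Einstein filling and $\gamma$ a smooth representative of its conformal infinity. By boundary regularity \cite{CDLS} and the Fefferman--Graham expansion \cite{FG}, the end contains a closed collar $U=(0,t_0]\times M$ on which
\begin{equation}\label{e2.1}
g=t^{-2}(dt^2+g_t),\qquad g_t=\gamma-t^2A+O(t^3).
\end{equation}
Here $A$ is the Schouten tensor of $\gamma$, of trace $s_\gamma/2(n-1)$. The expansion may be differentiated along $M$ and by $t\partial_t$. We take $t_0$ so small that $-\log t$ is convex on $U$. A geodesic in $U$ along which $t$ decreases at one instant then continues to move towards $M$.

Over an open set on which $\gamma$ is flat,
\begin{equation}\label{e2.2}
g_t=\gamma+t^nT+o(t^n).
\end{equation}
The tensor $T$ is a fixed multiple of the leading normal component of the Weyl curvature $W$ of $g$. A change of flat representative therefore multiplies it by a positive function. If $[\gamma]$ is conformally flat, then $|W|=O(t^3)$ throughout $U$.

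\medskip

Let $\hat X\to X$ be a connected covering, possibly trivial, and let $\hat U=(0,t_0]\times\hat M$ be one component of the preimage of $U$. Extend $t$ by the constant $t_0$ outside $\hat U$, so that $\log t$ is $1$-Lipschitz on $\hat X$. For $p\in\hat X$ and $x\in\hat M$, the quantity
\[
b_\tau(p,x)=d\big(p,(\tau,x)\big)+\log\tau
\]
is non-increasing as $\tau\downarrow0$, and is at least $\log t(p)$. Set
\begin{equation}\label{e2.3}
b(p,x)=\lim_{\tau\to0}b_\tau(p,x),\qquad P(p,x)=2e^{-b(p,x)}.
\end{equation}
In hyperbolic space, $P(p,\cdot)^2\gamma$ is the visual metric seen from $p$. In general,
\begin{equation}\label{e2.4}
|b(p,x)-b(p',x)|\leq d(p,p'),\qquad b(p,x)\geq\log t(p),
\end{equation}
with equality in the second inequality if $p=(t,x)$. It follows that the \emph{height} $h(p)=\sup_xP(p,x)$ is given by
\begin{equation}\label{e2.5}
h(p)=\frac{2}{t(p)}\,e^{-\dist(p,\hat U)}.
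\end{equation}
For $\hat X=X$, the width is $Wid\,X=\sup_X2/h$. If it is finite, then $X\setminus U$ is bounded, so $X$ is conformally compact with boundary $M$.

\begin{lemma}\label{l2.1}
The function $b(p,\cdot)$ is locally Lipschitz, and $b_\tau\to b$ locally uniformly on $\hat X\times\hat M$.
\end{lemma}

\begin{proof}
Fix $p$, a compact set $K\subset\hat M$, and $t_1<t(p)$. For $x\in K$ and $\tau<t_1$, take a unit speed minimizing geodesic from $p$ to $(\tau,x)$. Let $\sigma$ be the part of it after the last time $t=t_1$. Let $v$ and $w$ be the vertical and horizontal speeds of $\sigma$, so that $v^2+w^2=1$. The length of $\sigma$ is at most $C+\log(t_1/\tau)$, where $C=\max_Kd(p,(t_1,\cdot))$, while $\int v\geq\log(t_1/\tau)$. Hence
\[
\int_\sigma w^2\leq2\int_\sigma(1-v)\leq2C.
\]
If $d_\gamma(x,y)=\epsilon$ is small, choose a diffeomorphism $\phi$ of $\hat M$ taking $x$ to $y$, within $O(\epsilon)$ of the identity in $C^1$. The curve $(id\times\phi)\circ\sigma$ has speed at most $1+O(\epsilon)w^2$, and its initial point is within $O(\epsilon)$ of that of $\sigma$. Therefore $b_\tau(p,y)\leq b_\tau(p,x)+C'\epsilon$, with $C'$ independent of $\tau$. The functions $b_\tau$ are also $1$-Lipschitz in $p$. So they are equicontinuous, and the lemma follows.
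\end{proof}

Next let $\rho$ be a smooth positive function on an open subset of $\hat M$. Put
\[
J_\rho=\frac{s_{\rho^{-2}\gamma}}{2(n-1)}=\frac{\rho^2s_\gamma}{2(n-1)}+\rho\Delta\rho-\frac n2|\nabla\rho|^2 ,
\]
and consider the hypersurfaces $\Sigma_\epsilon=\{t=\epsilon\rho\}$. Write $S=\log(2/\epsilon)$.

\begin{lemma}\label{l2.2}
As $\epsilon\to0$, the following hold locally uniformly. The mean curvature $n\theta$ of $\Sigma_\epsilon$, with respect to the normal pointing towards infinity, satisfies
\begin{equation}\label{e2.6}
\theta=1+\tfrac4nJ_\rho\,e^{-2S}+O(e^{-3S}).
\end{equation}
The point $q\in\Sigma_\epsilon$ over $x$ satisfies
\begin{equation}\label{e2.7}
d(p,q)=S-\log\big(\rho(x)P(p,x)\big)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
In the metric $dt^2+g_t$, the unit normal $\bar\nu$ has $\bar\nu(t)=-1+\frac12\epsilon^2|\nabla\rho|^2+O(\epsilon^3)$. By \eqref{e2.1}, the mean curvature is $\bar H=\epsilon\Delta\rho+\epsilon\rho\,\mathrm{tr}A+O(\epsilon^2)$. Thus $n\theta=t\bar H-n\bar\nu(t)=n+\epsilon^2J_\rho+O(\epsilon^3)$, which is \eqref{e2.6}. Equation \eqref{e2.7} follows from Lemma~\ref{l2.1}.
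\end{proof}

Suppose a geodesic realizes the distance from $p$ to a compact piece of $\Sigma_\epsilon$ at an interior point of that piece, with $\epsilon$ small. By the convexity of $-\log t$, it leaves $\Sigma_\epsilon$ along the normal pointing away from infinity. It has no focal points before $p$. Let $n\theta(a)$ be the mean curvature of the parallel hypersurface at distance $a$ along it. Then \eqref{e1.1} and the Riccati equation give
\begin{equation}\label{e2.8}
\theta'(a)\geq\theta(a)^2-1.
\end{equation}

We fix the notation
\[
q=\frac{2n}{n-2},\qquad a_n=\frac{n-2}{4(n-1)},\qquad c_n=\frac{n(n-2)}4,\qquad \omega_n=\vol S^n,\qquad L=-\Delta+a_ns_\gamma .
\]
A \emph{subsolution} is a function $u\geq0$ in $L^q_{loc}$ such that
\begin{equation}\label{e2.9}
Lu\leq c_nu^{q-1}
\end{equation}
in the sense of distributions. Its \emph{mass} is $\int u^q$. Both notions are unchanged if $\gamma$ is replaced by $\psi^{4/(n-2)}\gamma$ and $u$ by $u/\psi$. Finally, let
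\[
\Theta(p)=\lim_{r\to\infty}\frac{\vol B_p(r)}{\vol_{\HH^{n+1}}B(r)} .
\]
By the Bishop--Gromov theorem, this ratio lies between $\Theta(p)$ and $1$ for all $r$, and $\Theta(p)=1$ only if $\hat X=\HH^{n+1}$.

The next result is the form of the estimates of \cite{LQS,MWYZ} that we need. We include a proof, since $\hat M$ may be non-compact and no sign is assumed on $s_\gamma$.

\begin{proposition}\label{p2.3}
For each $p\in\hat X$, the function $u_p=P(p,\cdot)^{(n-2)/2}$ is a subsolution on $\hat M$, of mass at most $\omega_n\Theta(p)$.
\end{proposition}

\begin{proof}
Suppose a smooth function $w$ satisfies $w\geq u_p$ near $x$, with equality at $x$. Put $\rho=w^{-2/(n-2)}$. The inequality $Lw\leq c_nw^{q-1}$ at $x$ is equivalent to $J_\rho(x)\leq n/2$. Suppose it fails. After multiplying $\rho$ by $1-\eta\,d_\gamma(x,\cdot)^2$ with $\eta$ small, we have $J_\rho>n/2$ on a small closed ball $K$ about $x$, and $\rho P(p,\cdot)<1$ on $K$ except at $x$, where it equals $1$.

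By \eqref{e2.7}, the distance from $p$ to the part of $\Sigma_\epsilon$ over $K$ is $S+o(1)$, and it is attained at an interior point. By \eqref{e2.6}, $\theta(0)\geq\coth(S-c)$ for some $c>0$ independent of $\epsilon$. Then \eqref{e2.8} produces a focal point within distance $S-c$, a contradiction. So \eqref{e2.9} holds in the viscosity sense. Since $u_p$ is continuous, it also holds in the sense of distributions \cite{I}.

For the mass, fix a compact set $K\subset\hat M$ and $\eta>0$. By Lemma~\ref{l2.1} there is $t_1$ such that $B_p(r)$ contains
\[
\{(t,x):x\in K,\ e^{b(p,x)+\eta-r}<t<t_1\}.
\]
Integrating the volume form of \eqref{e2.1} over this set gives
\[
\liminf_{r\to\infty}e^{-nr}\vol B_p(r)\geq\frac{e^{-n\eta}}n\int_Ke^{-nb}.
\]
Since $\vol_{\HH^{n+1}}B(r)\sim\omega_ne^{nr}/(n2^n)$ and $u_p^q=2^ne^{-nb}$, the result follows.
\end{proof}

\section{Subsolutions on Coverings.}

{\bf \S3.1.} We begin with domains in the round sphere $(S^n,g_0)$. Let $\Lambda_\epsilon$ be the $\epsilon$-neighborhood of a compact set $\Lambda$, and consider the condition
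\begin{equation}\label{e3.1}
\vol\Lambda_\epsilon\leq C\epsilon^{4n/(n+2)}\quad\text{for all }\epsilon>0.
\end{equation}
It holds if $\Lambda$ is finite. The limit set of a non-elementary convex cocompact group is Ahlfors $\delta$-regular \cite{S}, so that $\vol\Lambda_\epsilon\leq C\epsilon^{n-\delta}$. Since $n-\delta_n=4n/(n+2)$, \eqref{e1.3} implies \eqref{e3.1}. Also $\delta_n<n-2$, so by general position $\Omega$ is connected and simply connected. Thus $\pi_1(M_\Gamma)=\Gamma$.

The first half of the next proof is a standard removable singularity argument, as in \cite{BP}.

\begin{lemma}\label{l3.1}
Suppose $\Lambda$ satisfies \eqref{e3.1}. Let $u\not\equiv0$ be a subsolution on $S^n\setminus\Lambda$ of mass at most $\omega_n$. Then its mass equals $\omega_n$, and $u^{4/(n-2)}g_0$ is the visual metric of a point of $\HH^{n+1}$.
\end{lemma}

\begin{proof}
Choose cut-off functions $\chi_\epsilon$ which vanish on $\Lambda_\epsilon$, equal $1$ outside $\Lambda_{3\epsilon}$, and satisfy $|\nabla^j\chi_\epsilon|\leq C\epsilon^{-j}$ for $j=1,2$. Test \eqref{e2.9} with $\chi_\epsilon\varphi$, where $\varphi\geq0$ is smooth on $S^n$. By H\"older's inequality and \eqref{e3.1}, the terms containing derivatives of $\chi_\epsilon$ are bounded by
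\[
C\epsilon^{-2}\int_{\Lambda_{3\epsilon}}u\ \leq\ C\epsilon^{-2}(\vol\Lambda_{3\epsilon})^{\frac{n+2}{2n}}\|u\|_{L^q(\Lambda_{3\epsilon})}\ \leq\ C\|u\|_{L^q(\Lambda_{3\epsilon})}\to0.
\]
Hence \eqref{e2.9} holds on all of $S^n$.

The function $u^{q-1}$ lies in $L^{q/(q-1)}\subset H^{-1}$. Let $v\in H^1$ solve $Lv=c_nu^{q-1}$. The Green's function of $L$ is positive, so $u\leq v$. The sharp Sobolev inequality gives
\begin{equation}\label{e3.2}
c_n\omega_n^{2/n}\|v\|_q^2\leq\int vLv\leq c_n\|u\|_q^{q-1}\|v\|_q .
\end{equation}
Therefore $\|u\|_q\leq\|v\|_q\leq\omega_n^{-2/n}\|u\|_q^{q-1}$. Since $u\not\equiv0$, this says $\int u^q\geq\omega_n$. So equality holds throughout. Then $u=v$ is an extremal of the Sobolev inequality, of mass $\omega_n$, and these extremals are exactly the conformal factors of the visual metrics.
\end{proof}

\begin{proposition}\label{p3.2}
Suppose \eqref{e1.3} holds and $\Gamma\in\mathcal G$. Let $X$ be an Einstein filling of $(M_\Gamma,[\gamma])$ for which $\pi_1(M_\Gamma)\to\pi_1(X)$ is injective. Then $X$ is isometric to $\HH^{n+1}/\Gamma$, by an isometry inducing the identity on $M_\Gamma$.
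\end{proposition}

\begin{proof}
Let $\hat X$ be the universal cover. By injectivity, $\hat M=\Omega$. For any $p$, Proposition~\ref{p2.3} gives a positive subsolution on $\Omega$ of mass at most $\omega_n\Theta(p)$. Passing to the round metric and applying Lemma~\ref{l3.1}, we get $\Theta(p)=1$. Hence $\hat X=\HH^{n+1}$.

It remains to identify the deck group. Let $E(x)\in S^n$ be the endpoint of the ray $t\mapsto(t,x)$. For each $\tau$, the map $E$ is the hyperbolic Gauss map of the hypersurface $\{t=\tau\}$. It therefore pulls back the conformal structure of $S^n$ to that of $g((I+B_\tau)\cdot,(I+B_\tau)\cdot)$, where $B_\tau=I+O(\tau^2)$ is the shape operator. Letting $\tau\to0$ shows that $E$ is a conformal immersion. By Liouville's theorem it is the restriction of a M\"obius transformation, which we may take to be the identity. Since $E$ is equivariant, $\pi_1(M_\Gamma)$ then acts on $\HH^{n+1}$ as $\Gamma$.

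Suppose $\phi$ is a deck transformation not in $\Gamma$, so that $\phi\hat U$ is disjoint from $\hat U$. The set $\Omega$ is open and dense, so it meets $\phi\Omega$. This gives two asymptotic rays, one in $\hat U$ on which $t\to0$, and one in $\phi\hat U$ on which $t=t_0$. That is impossible, because $\log t$ is $1$-Lipschitz.
\end{proof}

\medskip

{\bf \S3.2.} We now turn to Theorem~\ref{tB}. The operator \eqref{e1.4} enters through the following computation.

\begin{lemma}\label{l3.3}
Let $\hat M$ cover $(M,\gamma)$, and let $\lambda$ be the bottom of the spectrum of $\mathcal S$ on $\hat M$. Let $w\in L^q(\hat M)$ be non-negative, locally Lipschitz and not identically zero. If $Lw\leq\beta w$ weakly on $\{w>0\}$ for a constant $\beta$, then $a_n\lambda\leq\beta$.
\end{lemma}

\begin{proof}
Put $f=w^{q/2}\in L^2$. Testing with $\chi^2w^{q-1}$, where $\chi$ has compact support, gives
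\[
\int\frac{4(q-1)}{q^2}\chi^2|\nabla f|^2+\frac4q\chi f\langle\nabla\chi,\nabla f\rangle+a_ns_\gamma\chi^2f^2\ \leq\ \beta\int\chi^2f^2 .
\]
Take $\chi\uparrow1$ with $\|\nabla\chi\|_\infty\to0$. Since $s_\gamma$ is bounded, the Cauchy--Schwarz inequality first shows that $\nabla f\in L^2$. The middle term then tends to zero. Finally,
\[
\frac{4(q-1)}{q^2}=\frac{n^2-4}{n^2}=a_n\,\frac{4(n-1)(n+2)}{n^2},
\]
so the limiting inequality gives $a_n\lambda\int f^2\leq\beta\int f^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tB}]
Let $\hat X$ be the universal cover of $X$, so that $\hat M$ is the covering in the statement. Fix $p\in\hat X$ and let $u=u_p$. By Proposition~\ref{p2.3}, $u\in L^q(\hat M)$. Since $u^{q-2}=P^2\leq h(p)^2$, we have $Lu\leq c_nh(p)^2u$. As $c_n/a_n=n(n-1)$, Lemma~\ref{l3.3} gives
\begin{equation}\label{e3.3}
h(p)^2\geq\frac{\lambda}{n(n-1)}\quad\text{for all }p\in\hat X.
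\end{equation}
By \eqref{e2.5}, all of $\hat X$ lies within a bounded distance of $\hat U$. A second lift of $U$ would contain points arbitrarily far from $\hat U$, so there is none. Thus $\pi_1(M)\to\pi_1(X)$ is onto. The height on $\hat X$ is then the lift of the height on $X$, and \eqref{e3.3} is \eqref{e1.5}. In particular, $X$ has no other ends.

The coefficient of $-\Delta$ in $a_n^{-1}L$ is $4(n-1)/(n-2)$, which is larger than that in $\mathcal S$. So $L$ is coercive on $H^1(\hat M)$. Since $\hat M$ has bounded geometry, $H^1\subset L^q$, and hence $\hat Y=Y(\hat M,[\gamma])>0$. Let $v\in H^1(\hat M)$ solve $Lv=c_nu^{q-1}$. By elliptic regularity $v$ is $C^1$. Lemma~\ref{l3.3} with $\beta=0$ shows that $(u-v)_+\equiv0$, i.e.\ $u\leq v$. As in \eqref{e3.2},
\[
a_n\hat Y\|v\|_q^2\leq c_n\|u\|_q^{q-1}\|v\|_q ,\qquad\text{so that}\qquad\int u^q\geq\Big(\frac{\hat Y}{n(n-1)}\Big)^{n/2}.
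\]
Since $Y(S^n)=n(n-1)\omega_n^{2/n}$, Proposition~\ref{p2.3} now gives $\Theta(p)\geq(\hat Y/Y(S^n))^{n/2}$.
\end{proof}

\section{Fillings of Arbitrary Topology.}

In this section we assume \eqref{e1.3} and prove Theorem~\ref{tA}. The task is to remove the hypothesis on $\pi_1$ from Proposition~\ref{p3.2}. We show that when the systole is large, most of the mass of each $u_p$ lies in one ball of fixed radius. The position of this ball then serves as a coarse retraction of $X$ onto $M_\Gamma$.

For $z\in\HH^{n+1}$, write the visual metric of $z$ on $\Omega$ as $P_z^2\gamma$. The function $z\mapsto\sup_\Omega P_z$ is positive, lower semicontinuous and $\Gamma_0$-invariant, and it tends to infinity as $z$ approaches $\Omega$. Since $(\HH^{n+1}\cup\Omega)/\Gamma_0$ is compact,
\begin{equation}\label{e4.1}
h_0:=\inf_z\ \sup_\Omega P_z>0.
\end{equation}

\begin{proposition}\label{p4.1}
Given $\eta\in(0,\frac14]$, there are $D,R,\kappa>0$ such that the following holds. Let $\Gamma\in\mathcal G$ with $\sys M_\Gamma\geq R$, and let $\gamma'$ be a metric on $M_\Gamma$ with $\|\gamma'-\gamma\|_{C^2}\leq\kappa$. Let $u$ be a Lipschitz subsolution on $(M_\Gamma,\gamma')$ of mass at most $\omega_n$. Suppose $u$ attains its maximum $h^{(n-2)/2}$ at $x$, and $h\geq h_0/2$. Then
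\begin{equation}\label{e4.2}
h>\frac{h_0}2\qquad\text{and}\qquad\int_{B_x(D)}u^q\geq(1-\eta)\omega_n .
\end{equation}
\end{proposition}

\begin{proof}
Otherwise there are data $\Gamma_j,\gamma_j,u_j,x_j,h_j$ which satisfy the hypotheses with $D=R=1/\kappa=j$ and violate \eqref{e4.2}. Lift them to $\Omega$. After translating by elements of $\Gamma_0$ and passing to a subsequence, $x_j\to x\in\Omega$. The systoles tend to infinity, so any compact set $K\subset\Omega$ embeds in the $j$-th quotient for $j$ large. Hence $\int_Ku_j^q\leq\omega_n$ for $j$ large.

\smallskip
\noindent{\bf Case I. The $h_j$ are bounded.} Then the $u_j$ are uniformly bounded and satisfy $\Delta_{\gamma_j}u_j\geq-Cu_j$. The Caccioppoli inequality bounds them in $H^1_{loc}$. So a subsequence converges almost everywhere and in $L^q_{loc}$ to a subsolution $u$ on $(\Omega,\gamma)$ of mass at most $\omega_n$. The mean value inequality gives
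\[
(h_0/2)^{(n-2)/2}\leq u_j(x_j)\leq C\int_{B_{x_j}(1)}u_j ,
\]
so $u\not\equiv0$. By Lemma~\ref{l3.1}, $u=P_z^{(n-2)/2}$ for some $z$, and its mass is $\omega_n$. By \eqref{e4.1}, $\liminf h_j\geq h_0$. Also, some fixed ball about $x$ carries more than $(1-\eta)\omega_n$ of the mass of $u$. Thus both parts of \eqref{e4.2} hold for $j$ large, a contradiction.

\smallskip
\noindent{\bf Case II. A subsequence has $h_j\to\infty$.} Now the first part of \eqref{e4.2} holds, so the second must fail. Replace $\gamma_j$ by $h_j^2\gamma_j$, and $u_j$ by $h_j^{-(n-2)/2}u_j$, which has maximum $1$. In dilated coordinates centered at $x_j$, the metrics converge in $C^2_{loc}$ to a flat metric. As in Case I, we obtain a non-zero subsolution on $\RR^n$ of mass at most $\omega_n$. By Lemma~\ref{l3.1}, with $\Lambda$ a point, its mass equals $\omega_n$. So the second part of \eqref{e4.2} holds for $j$ large, again a contradiction.
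\end{proof}

\begin{proof}[Proof of Theorem~\ref{tA}]
Let $\eta$, $D$, $\Gamma$ and $\gamma'$ be as in Proposition~\ref{p4.1}, and let $X$ be an Einstein filling of $(M_\Gamma,[\gamma'])$. We apply \S2 with $\hat X=X$. Each $u_p$ is a Lipschitz subsolution of mass at most $\omega_n$, so the height $h$ never takes the value $h_0/2$. But $h$ is continuous and unbounded above, and $X$ is connected. Therefore
\begin{equation}\label{e4.3}
h>h_0/2\quad\text{on }X.
\end{equation}
In particular, $X$ is conformally compact with boundary $M_\Gamma$.

For each $p$, choose a maximum point $x(p)$ of $u_p$. By \eqref{e2.4}, we may take $x(p)=y$ when $p=(t,y)\in U$. By \eqref{e4.2} and \eqref{e4.3},
\begin{equation}\label{e4.4}
\int_{B_{x(p)}(D)}u_p^q\geq(1-\eta)\omega_n\quad\text{for all }p\in X.
\end{equation}

By Proposition~\ref{p2.3}, $\Theta(p)\geq1-\eta$ for all $p$. So every ball in $X$ has at least $1-\eta$ times the volume of the corresponding hyperbolic ball. For $\eta=\eta(n,\varepsilon)$ small, an Einstein metric with this property has all sectional curvatures within $\varepsilon$ of $-1$; see \cite[\S3]{A1} and the proof of \cite[Theorem 1.6]{LQS}. This proves (ii).

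For (i), take $\gamma'=\gamma$ and $\eta=\frac14$, and increase $R$ so that $R>6D$. Define $\epsilon_0$ by $e^{-n\epsilon_0}=\frac34$. If $d(p,p')\leq\epsilon_0$, then $u_{p'}^q\geq\frac34u_p^q$ by \eqref{e2.4}. So $u_{p'}$ has mass at least $\frac9{16}\omega_n$ in $B_{x(p)}(D)$, and at least $\frac34\omega_n$ in $B_{x(p')}(D)$. Its total mass is at most $\omega_n$, so these balls meet. Thus
\begin{equation}\label{e4.5}
d(p,p')\leq\epsilon_0\quad\Longrightarrow\quad d_\gamma\big(x(p),x(p')\big)\leq2D.
\end{equation}

Let $c$ be a loop in $M_\Gamma$ such that $\{t_0\}\times c$ bounds a singular disc in $X$. Triangulate the disc so finely that the images of adjacent vertices are within $\epsilon_0$ of each other. Send each vertex $p$ to $x(p)$, and each edge to a minimizing geodesic in $M_\Gamma$. If the triangulation is fine enough, the boundary polygon is homotopic to $c$. By \eqref{e4.5}, the boundary of each triangle goes to a loop of length at most $6D<\sys M_\Gamma$. Such a loop lifts to a closed loop in $\Omega$, and so is contractible. Hence $c$ is contractible in $M_\Gamma$.

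This shows that $\pi_1(M_\Gamma)\to\pi_1(X)$ is injective, and (i) follows from Proposition~\ref{p3.2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c1.1}]
Take $\Lambda$ to be a round $S^{m-1}$, so that $\Omega$ is conformal to $S^k(1)\times\HH^m$, and let $\gamma$ be the product metric. The class $\mathcal G$ contains the fundamental group of every closed hyperbolic $m$-manifold $N$, and the systole is twice the injectivity radius of $N$. Here $\delta=n-k-1$. So \eqref{e1.3} holds for $k\geq3$, and for $k=2$ when $n\leq6$.
\end{proof}

\begin{remark}\label{r4.2}
{\bf (i)} Some condition on the systole is needed even when $\delta=0$. For a short circle, $S^1\times S^{n-1}$ is filled both by $\HH^{n+1}/\mathbb Z$ and by AdS--Schwarzschild metrics \cite{HP}.

{\bf (ii)} Theorem~\ref{tA} fails for $\delta=n-2$. Let $N$ be any closed hyperbolic $(n-1)$-manifold. Consider the extremal black hole metric \cite{B}
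\[
g=V^{-1}dr^2+Vd\theta^2+r^2g_N,\qquad V=r^2-1+\frac{2r_0^n}{(n-2)r^{n-2}},\qquad r_0^2=\frac{n-2}n,
\]
on $r>r_0$, with $\theta$ of period $2\pi$. Since $V$ has a double zero at $r_0$, this is a complete Einstein metric with a cusp. It fills $S^1(1)\times N$, which is also the conformal infinity of the hyperbolic metric on $B^2\times N$.

{\bf (iii)} For $\Gamma$ as in Theorem~\ref{tA}(i), the class $[\gamma]$ has exactly one preimage under the boundary map of $\HH^{n+1}/\Gamma$, and it is a regular value by \cite{Le}. It has no preimage under the boundary map of any other manifold. By Theorem~\ref{tA}(ii) with $\varepsilon=\frac12$, once the systole is large enough, a whole neighborhood of $[\gamma]$ is omitted by the boundary map of every manifold which is not aspherical.
\end{remark}

\section{The Sign of the Stress-Energy Tensor.}

In this section $\hat X=X$. Suppose a closed hypersurface $F$ divides $M$ into two sides $D_+$ and $D_-$. Let $\rho_\pm$ be smooth functions on $\bar D_\pm$, positive in $D_\pm$, such that
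\begin{equation}\label{e5.1}
\rho_\pm=0\ \text{ and }\ |\nabla\rho_\pm|=1\ \text{ on }F,\qquad s_{\rho_\pm^{-2}\gamma}\geq-n(n-1)\ \text{ on }D_\pm .
\end{equation}
In Theorem~\ref{tC}, $\rho_\pm^{-2}\gamma$ will be the two hyperbolic metrics. Define $1$-Lipschitz functions on $X$ by
\[
r_\pm(p)=\max_{x\in D_\pm}\log\big(\rho_\pm(x)P(p,x)\big).
\]
We will prove that $r_++r_-\leq0$. For hyperbolic space this says $4\rho_+(x)\rho_-(y)\leq|x-y|^2$, which in the plane is Lavrentiev's inequality for the conformal radii of disjoint domains. The proof adapts to two sides of one boundary component the Busemann function argument used in \cite{CaG,W} for two different components.

Let
\[
m(r)=\int_{-\infty}^r\cosh^{-n}\sigma\,d\sigma\Big/\int_{-\infty}^\infty\cosh^{-n}\sigma\,d\sigma .
\]
Then $m(r)+m(-r)=1$ and $m''=-n\tanh(r)\,m'$.

\begin{lemma}\label{l5.1}
The functions $m(r_+)$ and $m(r_-)$ are subharmonic on $X$.
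\end{lemma}

\begin{proof}
Write $\rho=\rho_+$ and $r=r_+$, and let $p$ range over a fixed compact set. Since $\rho$ vanishes on $F$, there is a compact domain $K\subset D_+$ outside whose interior $\rho P(p,\cdot)\leq\frac12e^{r(p)}$. Let $r_\epsilon(p)$ be $S$ minus the distance from $p$ to the part of $\Sigma_\epsilon$ over $K$. By \eqref{e2.7}, $r_\epsilon\to r$ uniformly, and for $\epsilon$ small the distance is attained at interior points.

By \eqref{e5.1}, $J_\rho\geq-n/2$. So \eqref{e2.6} gives $\theta(0)\geq\tanh(S-c_\epsilon)$, with constants $c_\epsilon\to0$. By \eqref{e2.8}, $\theta(a)\geq\tanh(S-c_\epsilon-a)$. The Laplacian comparison theorem for the distance to a hypersurface therefore gives
\[
\Delta r_\epsilon\geq n\tanh(r_\epsilon-c_\epsilon)
\]
in the barrier sense, with barriers of unit gradient. Hence $m(r_\epsilon-c_\epsilon)$ is subharmonic, and so is its uniform limit $m(r)$.
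\end{proof}

\begin{lemma}\label{l5.2}
Given $\eta\in(0,1)$, there is $t_1>0$ such that for all $p\in X$ and $x,y\in M$,
\begin{equation}\label{e5.2}
b(p,x)+b(p,y)\geq2\log\min\{t_1,(1-\eta)d_\gamma(x,y)\}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $t_1<t_0$ so that $g_t\geq(1-\eta)^2\gamma$ for $t\leq t_1$. Consider a curve from $(\tau,x)$ to $(\tau,y)$. If it reaches $t=t_1$, its length is at least $2\log(t_1/\tau)$. If not, apply the map $(t,z)\mapsto(t,(1-\eta)d_\gamma(x,z))$ to the hyperbolic upper half-plane, which does not increase length. This shows that the length is at least $2\log((1-\eta)d_\gamma(x,y)/\tau)$. Now use the triangle inequality through $p$, and let $\tau\to0$.
\end{proof}

In particular, suppose $p=(t,z)$ and take $y=z$ in \eqref{e5.2}. Then $b(p,x)\to\infty$ as $t\to0$, uniformly as long as $d_\gamma(x,z)$ is bounded below.

\begin{proposition}\label{p5.3}
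On any Einstein filling, $r_++r_-\leq0$.
\end{proposition}

\begin{proof}
The assertion is equivalent to $\Phi\leq1$, where $\Phi=m(r_+)+m(r_-)$ is subharmonic. Suppose $\sup\Phi>1$. Along a vertical ray over a point of $D_+$, we have $r_+\to\infty$ and $r_-\to-\infty$, so $\Phi\to1$. By the strong maximum principle, the supremum is therefore not attained.

Let $p_j$ be a maximizing sequence. For $j$ large, $r_\pm(p_j)$ are bounded below, and
\begin{equation}\label{e5.3}
r_+(p_j)+r_-(p_j)\geq c>0 .
\end{equation}
By \eqref{e2.5}, the $p_j$ stay within a bounded distance of $U$. So a subsequence converges to a point $z\in M$. Let $x_j\in D_+$ and $y_j\in D_-$ realize $r_+(p_j)$ and $r_-(p_j)$. Then $b(p_j,x_j)$ and $b(p_j,y_j)$ are bounded above. By the remark after Lemma~\ref{l5.2}, $x_j\to z$ and $y_j\to z$.

Thus $z\in F$. Every path from $x_j$ to $y_j$ crosses $F$, so \eqref{e5.1} gives
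\[
4\rho_+(x_j)\rho_-(y_j)\leq\big(\rho_+(x_j)+\rho_-(y_j)\big)^2\leq(1+o(1))\,d_\gamma(x_j,y_j)^2 .
\]
Together with \eqref{e5.2}, this gives $\limsup\,(r_+(p_j)+r_-(p_j))\leq-2\log(1-\eta)$ for every $\eta$. This contradicts \eqref{e5.3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tC}]
Fix $x\in F$. Choose the representative $\gamma$ and coordinates centered at $x$ so that, near $x$, $\gamma$ is Euclidean, $F=\{x^1=0\}$ and $\rho_\pm=|x^1|$. For small $a>0$, let $x_\pm=(\pm a,0,\dots,0)$ and $p_a=(a,x)\in U$. Consider the semicircle
\[
t=a\sin\vartheta,\qquad x^1=-a\cos\vartheta,\qquad0<\vartheta<\pi,
\]
which joins $x_-$ to $x_+$ through $p_a$. By \eqref{e2.2}, its speed is
\[
\frac1{\sin\vartheta}+\frac12a^n\big(T_{11}(x)+o(1)\big)\sin^{n+1}\vartheta ,
\]
where the error tends to zero with $a$, uniformly in $\vartheta$. Its ends are asymptotic to the vertical rays over $x_\pm$. Hence, with $\beta_n=\frac12\int_0^\pi\sin^{n+1}\vartheta\,d\vartheta$,
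\[
b(p_a,x_+)+b(p_a,x_-)\leq\log(4a^2)+\beta_nT_{11}(x)a^n+o(a^n).
\]
Using $x_\pm$ as competitors in the definition of $r_\pm$, and then Proposition~\ref{p5.3}, we obtain
\begin{equation}\label{e5.4}
0\leq-r_+(p_a)-r_-(p_a)\leq\beta_nT_{11}(x)a^n+o(a^n).
\end{equation}
This proves \eqref{e1.6}.

Now suppose $T_{11}(x)=0$. The function $1-\Phi=m(-r_-)-m(r_+)$ is non-negative and superharmonic. By \eqref{e5.4}, it is $o(a^n)$ at $p_a$. On the other hand, \eqref{e2.1} gives
\[
\Delta(t^n+t^{n+1})=(n+1)t^{n+1}+O(t^{n+2})>0
\]
for small $t$. If $1-\Phi$ were not identically zero, it would be positive, and the maximum principle would give $1-\Phi\geq c\,t^n$ near $M$. So $\Phi\equiv1$.

Put $r=r_+=-r_-$. By Lemma~\ref{l5.1}, $m(r)$ is harmonic, and so $r$ is smooth. Each function $b(\cdot,y)$ is a limit of distance functions, so it decreases at unit rate along some geodesic from any given point. Therefore $|\nabla r|=1$, and then $\Delta r=n\tanh r$. The Bochner formula gives
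\[
|\nabla^2r|^2=n\tanh^2r=\frac{(\Delta r)^2}n,\qquad\text{so}\qquad\nabla^2r=\tanh r\,(g-dr^2).
\]
Thus $X=\RR\times N$ with $g=dr^2+\cosh^2r\,g_N$, where $g_N$ is Einstein. At the point $(r,y)$ one has $|W|=|W_N(y)|\cosh^{-2}r$. By \eqref{e2.4}, $t\leq Ce^{-r}$ on $X$. Since $[\gamma]$ is conformally flat, $|W|=O(t^3)=O(e^{-3r})$ as $r\to\infty$. Hence $W_N=0$, and $g$ is hyperbolic.
\end{proof}

\end{document}
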